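\documentclass[12pt]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand\FF{\mathbb{F}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\calG{\mathcal{G}}
\newcommand\calO{\mathcal{O}}
\newcommand\calS{\mathcal{S}}
\newcommand\calU{\mathcal{U}}
\newcommand\idm{\mathfrak{m}}
\newcommand\be{\mathbf{e}}
\newcommand\an{\mathrm{an}}
\newcommand\perf{\mathrm{perf}}
\newcommand\pr{\mathrm{pr}}
\newcommand\Kbar{\overline{K}}
\newcommand\Gcon{\Gamma_{\mathrm{con}}}
\newcommand\Galg{\Gamma^{\mathrm{alg}}}
\newcommand\Galgcon{\Gamma^{\mathrm{alg}}_{\mathrm{con}}}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dlog}{dlog}

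\begin{document}

\title{Full faithfulness for fundamental groups of curves over local fields
of characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Let $K$ be a local field of characteristic $p>0$, or a subfield of one.
We show that every open homomorphism, over the Galois group of $K$, from the
tame fundamental group of a smooth curve to that of a non-isotrivial
hyperbolic curve comes from a dominant morphism, unique once Frobenius is
inverted. This is the equal characteristic counterpart of Mochizuki's
Hom-form of the Grothendieck conjecture over $p$-adic fields. In place of
$p$-adic Hodge theory we use the method of de~Jong and Kedlaya for
overconvergent $F$-isocrystals. Along the way, we show that the new components
in the stable reductions of an abelian $p$-tower accumulate at algebraic points.
\end{abstract}

\section{Introduction}

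Tate \cite{tate} proved that over the integers of a $p$-adic field, a
$p$-divisible group is determined by its Tate module. His work has been
continued in two directions. One is nonabelian: Mochizuki
\cite[Theorem~A]{mo99} used Hodge-Tate theory to prove that dominant morphisms
to a hyperbolic curve over a $p$-adic field are the same as open homomorphisms
of fundamental groups. The other is to equal characteristic, where de~Jong
\cite{dj98} proved Tate's extension theorem, and Kedlaya \cite{ked} developed
the method into a full faithfulness theorem for overconvergent $F$-isocrystals.

It is natural to ask for a statement which is both nonabelian and in equal
characteristic. There are reasons for doubt. In characteristic $p$ the
fundamental group sees only the \'etale part of the $p$-divisible group of a
Jacobian, and there is no Hodge-Tate decomposition. Moreover, over a local
field, Kummer theory at the other primes does not distinguish nearby points.
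Nevertheless the statement is true.

For a field $K$ of characteristic $p$, put $G_K = \Aut(\Kbar/K)$. For a smooth
geometrically connected curve $X$ over $K$, let
\[
1 \to \Delta_X \to \Pi_X \to G_K \to 1
\]
be the exact sequence of tame fundamental groups. If $X$ is proper these are the
usual \'etale fundamental groups, and we use the same notation for projective
varieties. These groups depend only on the perfection $X^{\perf}$. We call $X$
\emph{isotrivial} if $X_{\Kbar}$ can be defined over $\overline{\FF}_p$.

\begin{theorem} \label{thm:main}
Let $K$ be a subfield of a local field of characteristic $p$, and let $Y$ be a
non-isotrivial hyperbolic curve over $K$. Let $X$ be a smooth curve or a smooth
projective variety, geometrically connected over $K$. Then the natural map
\[
\Hom^{\mathrm{dom}}_{K}(X^{\perf}, Y^{\perf}) \longrightarrow
\Hom^{\mathrm{open}}_{G_K}(\Pi_X, \Pi_Y)/\Delta_Y,
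\]
from dominant morphisms to $\Delta_Y$-conjugacy classes of continuous open
homomorphisms over $G_K$, is bijective.
\end{theorem}

The elements on the left are represented by dominant $K$-morphisms from $X$ to
Frobenius twists of $Y$. In particular, two non-isotrivial hyperbolic curves
over $\FF_q((t))$ whose fundamental groups are isomorphic over $G_K$ become
isomorphic after Frobenius twists. The hypothesis on $Y$ cannot simply be
dropped: if $Y$ comes from a finite field, the profinite powers of Frobenius
give nongeometric automorphisms of $\Pi_Y$.

The earlier results in characteristic $p$ concern finite or finitely generated
fields. The statement for isomorphisms is due to Tamagawa \cite{ta97} and
Mochizuki \cite{mo07b} over finite fields, and to Stix \cite{st1, st2} for
non-isotrivial curves over finitely generated fields. Sa\"\i di and Tamagawa
\cite{sata} treat homomorphisms of Galois groups of global function fields
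under local hypotheses. Every finitely generated field of characteristic $p$
embeds in a local field, so Theorem~\ref{thm:main} contains the non-isotrivial
case of Stix's theorem. We do not treat the wild fundamental groups of affine
curves.

The proof has three steps. First, we construct $p$-towers over $Y$ whose stable
reductions acquire components of positive genus over smaller and smaller discs.
The idea of finding such components near the zeroes of a differential form is
due to Lepage \cite{lep} in mixed characteristic; see also \cite{mt}. Our supply
of towers comes from theorems of Raynaud \cite{ray} and Tamagawa \cite{ta04}.
Second, an open homomorphism matches these components with components over $X$.
In the limit we get infinitely many pairs of points of $X$ and $Y$ with
corresponding decomposition groups. Third, the argument of de~Jong and Kedlaya
turns the resulting equalities of Kummer classes into an equation in a formal
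group, and this equation forces the pairs onto an algebraic curve.

The third step needs points defined over finite extensions of $K$, since Kummer
maps acquire large kernels over the completed perfection of $K$. That our limit
points are algebraic is Proposition~\ref{prop:alg}, which applies to any curve
and may have other uses.

\section{Definitions and notations}

Except in Sections~\ref{sec:tate} and~\ref{sec:end}, we have $K = k((t))$ with
$k$ finite, $\calO = k[[t]]$ and $\idm_K = t\calO$. To \emph{enlarge} $K$ is to
replace it by a finite extension. Let $C$ be the completion of $\Kbar$, and fix
an odd prime $\ell \neq p$. Radii of closed discs are taken in $|C^*|$.

Let $X$ be a smooth proper curve of genus $g$ over $K$ with a semistable model;
see \cite{bl} for the theory we use. Let $X^{\an}$ be its Berkovich space over
$C$. We write $V(X)$ for the finite set of points $v \in X^{\an}$ whose residue
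curve $X_v$ has positive genus. Under a finite morphism, the preimages of such a
point again have positive genus. A Galois cover \emph{splits} at a point of
$X^{\an}$ if the points above it have trivial stabilizers; it is then trivial
over a neighborhood.

A \emph{formal fibre} is the preimage of a closed point under the reduction map.
It is an open disc or an open annulus. The skeleton of $X^{\an}$ is a copy of the
dual graph of the special fibre, and its complement is a disjoint union of open
unit discs. Radii are measured in these discs, and points of the skeleton have
radius~$1$. Galois covers of degree prime to $p$ extend, after enlarging $K$, to
finite admissible covers of semistable models. This also holds for covers
ramified at the marked points of a stable pointed model.

For a form $\omega \in H^0(X_C, \Omega^1)$, let $\|\omega\|$ be its norm as a
section of the dualizing sheaf of the model. This is a continuous function on
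$X^{\an}$; let $|\omega|$ be its maximum. For a closed disc $D$ with unit
coordinate $z$, put $|\omega|_D = \sup_D |\omega/dz|$.

\begin{lemma} \label{lem:lower}
There is $c_0>0$ such that $|\omega|_D \geq c_0 |\omega| r^{2g-1}$ for every
$\omega$ and every closed disc $D$ of radius $r$ disjoint from the skeleton.
\end{lemma}
\begin{proof}
A nonzero $\omega$ has $2g-2$ zeroes, so the slopes of $\log \|\omega\|$ along
the skeleton are bounded independently of $\omega$. Hence
$\|\omega\| \geq c_0|\omega|$ on the skeleton. In passing from an open unit disc
to $D$ we lose at most a factor $r$ for each zero, and one more in rescaling the
coordinate.
\end{proof}

For an abelian variety or a $p$-divisible group $G$, let
$T(G) = \varprojlim G[p^n](\Kbar)$ be the \emph{\'etale Tate module}. We identify
connected $p$-divisible groups over $\calO$ with formal Lie groups. The generic
fibre of such a group is an open polydisc, and the closed polydiscs $U(\rho)$ of
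radius $\rho<1$ are subgroups. Up to universal homeomorphism, the maps $[p^n]$
form a $T(G)$-torsor over the abelian variety or the polydisc, which we call the
\emph{canonical torsor}. It is additive, so over $C$ it is invariant under
translation. Its fibre at a rational point $P$ is the Kummer class
$\kappa(P) \in H^1(G_K, T(G))$.

Let $J = \Jac(X)$. Then $T(J)$ is the maximal abelian pro-$p$ quotient of
$\Delta_X$, and of the geometric tame group of any dense open subset of $X$.
The Jacobian is uniformized by an extension of an abelian scheme $B$ by a torus;
let $\widehat{B}_X$ be the formal group of $B$. The following facts come from this
uniformization.
\begin{enumerate}
\item $T(\widehat B_X)$ is a submodule of $T(J)$ with free unramified quotient,
and the invariant forms on $\widehat B_X$ inject into $H^0(X, \Omega^1)$.
\item On a formal fibre $\calU$ with a base point, the Abel-Jacobi map induces
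$\iota: \calU \to \widehat B_X$, compatibly with forms. If the base point is
rational, then $\iota$ is given by elements of the completed local ring of the
model.
\item The restriction to $\calU$ of the $T(J)$-torsor on $X$ is induced from the
pullback by $\iota$ of the canonical torsor.
\end{enumerate}

\section{\'Etale Tate modules} \label{sec:tate}

In this section $K = k((t))$ with $k$ algebraically closed. We extract from
\cite{dj98} and \cite{ked} the information carried by $T(G)$. The arguments are
those behind the minimal slope theorem of Tsuzuki \cite{tsu} (see also
\cite{da}), and we claim no novelty for the method.

Put $\Omega = W(k)[[u]]$ with $u^\sigma = u^p$, and let $\Gcon \subset \Gamma$
and $\Galgcon \subset \Galg$ be as in \cite[Section~2]{ked}. For a $p$-divisible
group $G$ over $\calO$, let $M(G)$ be the Dieudonn\'e module over $\Omega$ of its
Serre dual, and put $M^\dagger(G) = M(G) \otimes \Gcon[1/p]$. These functors are
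covariant; \'etale groups have slope $1$ and multiplicative groups have slope
$0$. We use two theorems of de~Jong. The functor $M$ is an equivalence onto
Dieudonn\'e modules over $\Omega$ \cite{dj95}. Every morphism of
$(\sigma,\nabla)$-modules $M^\dagger(G) \to M^\dagger(H)$ comes from
$\Hom(G,H) \otimes \QQ$ \cite[Theorem~1.1]{dj98}.

\begin{lemma} \label{lem:quot}
Every quotient of the $(\sigma,\nabla)$-module $M^\dagger(G)$ is canonically of
the form $M^\dagger(E)$ for a homomorphism $G \to E$ of $p$-divisible groups over
$\calO$. The map $M(G)[1/p] \to M(E)[1/p]$ is surjective; in particular, $E$ is
connected if $G$ is.
\end{lemma}
\begin{proof}
Put $M = M(G)$, and let $N^\dagger$ be the kernel, of rank $r$. By Dwork's trick,
$M$ has a horizontal basis over the ring $\mathcal R^+$ of analytic functions on
the open unit disc. Over the Robba ring $\mathcal R$, the submodule $N^\dagger$
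is therefore spanned by horizontal sections. So
$\wedge^r N^\dagger \otimes \mathcal R$ has a generator in
$\wedge^r M \otimes \mathcal R^+$. The units of $\mathcal R$ lie in $\Gcon[1/p]$,
so this generator lies in $\wedge^r N^\dagger$, and its coordinates lie in
$\mathcal R^+ \cap \Gcon[1/p] = \Omega[1/p]$. Thus $N = M \cap N^\dagger$ has
rank $r$. The reflexive hull of $M/N$ is free over $\Omega$, contains $M/N$ with
finite colength, and inherits $F$, $V$ and $\nabla$. It defines $E$.
\end{proof}

\begin{lemma}[after de~Jong] \label{lem:mult}
Let $U$ be a $\sigma$-module over $\Gamma[1/p]$, pure of slope $1$. Let
$M_1 \subseteq M_2$ be $\sigma$-modules over $\Gcon[1/p]$ contained in $U$, with
generic slopes at most $1$. If $M_1$ spans $U$, then $1$ is not a generic slope
of $M_2/M_1$.
\end{lemma}
\begin{proof}
Let $m$ be the multiplicity of the slope $1$ in $M_2$. By the descending slope
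filtration \cite[Proposition~2.1]{ked}, after a harmless extension of
coefficients, $M_2 \otimes \Galgcon$ contains $m$ independent solutions of
$Fv = pv$. The multiplication map $\Galgcon \otimes_{\Gcon} \Gamma \to \Galg$ is
injective \cite[Proposition~4.1]{ked}, so $M_2 \otimes \Galgcon$ injects into
$U \otimes_\Gamma \Galg$. In the latter, the solutions form a space of dimension
$\rank U$ over the $\sigma$-invariant constants. Hence $m \leq \rank U$. But the
slope $1$ already has multiplicity at least $\rank U$ in $M_1$.
\end{proof}

Let $U_G$ be the slope $1$ quotient of $M(G) \otimes \Gamma[1/p]$. It corresponds
to the \'etale quotient of the generic fibre, so it is a faithful functor of the
Galois module $T(G)$. Following \cite{tsu}, we call $G$ \emph{saturated} if
$M^\dagger(G) \to U_G$ is injective.

\begin{prop} \label{prop:tate}
Let $G$ and $H$ be connected $p$-divisible groups over $\calO$.
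\begin{enumerate}
\item[(a)] $T(G)$ has no nonzero $G_K$-invariant linear form.
\item[(b)] If the generic fibre of $H$ is ordinary and its special fibre has no
multiplicative part, then $H$ is saturated.
\item[(c)] If $H$ is saturated, then
$\kappa: H(\idm_{K'}) \to H^1(G_{K'}, T(H))$ is injective for every finite
extension $K'$ of $K$.
\item[(d)] Let $H$ be saturated and let $\beta: T(G) \to T(H)$ be equivariant.
There are a connected saturated group $E$ and homomorphisms $\phi: G \to E$ and
$j: H \to E$, canonically attached to $\beta$, such that $M^\dagger(j)$ is
injective and $T(\phi) = T(j) \circ \beta$.
\end{enumerate}
\end{prop}
\begin{proof}
The series $[p]$ has no linear term, so $\bigcap_n p^n E(\idm_K) = 0$ for any
connected $E$. In particular $\Hom(\QQ_p/\ZZ_p, E) = 0$.

(a) Such a form gives a nonzero map $M^\dagger(G) \to U_{\QQ_p/\ZZ_p}$. Its image
is $M^\dagger(E)$ with $E$ connected, and it contains $M^\dagger(\QQ_p/\ZZ_p)$ by
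Lemma~\ref{lem:mult}. This yields a nonzero map $\QQ_p/\ZZ_p \to E$, which is
impossible.

(b) Let $M^\dagger(E)$ be the image of $M^\dagger(H)$ in $U_H$. The kernel has all
generic slopes $0$, so the sum of the slopes is the same for $H$ and $E$. This
sum does not change under specialization. As all slopes of the special fibre of
$H$ are positive, the kernel is zero.

(c) The extension of $\Gcon$ attached to $K'$ is finite free, and that of
$\Gamma$ is its base change. So $H$ stays saturated, and we may assume $K' = K$.
If $H'$ is any saturated group, an invariant vector of $T(H')$ gives a map
$M^\dagger(\QQ_p/\ZZ_p) \to U_{H'}$, which lands in $M^\dagger(H')$ by
Lemma~\ref{lem:mult}. Thus a nonzero multiple of the vector comes from a
homomorphism $\QQ_p/\ZZ_p \to H'$. In particular $T(H)^{G_K} = 0$.

Now suppose $\kappa(P) = 0$, so that $P$ has a $G_K$-invariant compatible system
$(P_n)$ of $p^n$-th roots. The point $P$ defines an extension $H'$ of
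$\QQ_p/\ZZ_p$ by $H$, which is saturated, and $(P_n)$ is an invariant vector of
$T(H')$ above $1 \in \ZZ_p$. By the previous paragraph, some $p^m P$ is infinitely
divisible in $H(\idm_K)$, hence zero. Then $(p^m P_n)_n$ is an invariant vector of
$T(H)$ whose $m$-th term is $P$. So $P=0$.

(d) Apply Lemma~\ref{lem:quot} to the image of the map
$M^\dagger(G \times H) \to U_H$ given by $\beta$ and the identity. This image
$M^\dagger(E)$ contains $M^\dagger(H)$. By Lemma~\ref{lem:mult} the induced map
$U_E \to U_H$ is an isomorphism, and all the assertions follow.
\end{proof}

\section{Algebraicity of limit points}

Let $X$ be a smooth proper curve of genus $g$ over $K$ with a semistable model.
Let $T$ be a free quotient of the Galois module $T(\Jac X)$ such that
$T(\widehat B_X) \to T$ is nonzero, and let $X_n \to X_{\Kbar}$ be the cover with
group $T/p^nT$. Fix an integer $c>0$. We call $\xi \in X^{\an}$ \emph{special of
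level $n$} if it lies below a point of $V(X_n)$ and $X_{n-c}$ splits at $\xi$.

Such a point has at least $p^{(n-c)\rank T}$ preimages in $V(X_n)$, while $X_n$
has genus at most $g p^{n \rank T}$. Hence
\begin{equation} \label{eq:count}
\text{there are at most $g p^{c \rank T}$ special points of each level.}
\end{equation}
They are permuted by $G_K$. This bounds their separable degree but says nothing
about inseparability, which we control by moving $t$.

\begin{lemma} \label{lem:ax}
Let $a \in C$ with $|a| \leq 1$, and let $0<r,s<1$. Suppose that
$|\gamma a - a| \leq r$ for every isometric $k$-automorphism $\gamma$ of $C$ with
$|\gamma(t)/t - 1| < s$. Then for every $m$, the distance from $a$ to $K^{1/p^m}$
is at most $2r s^{-1/p^m}$.
\end{lemma}
\begin{proof}
The hypothesis applies to $\gamma \in G_K$. By the theorem of Ax \cite{ax} in
characteristic $p$, there is $b = \sum_{i \in \ZZ[1/p]} b_i t^i$ in $K^{\perf}$
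with $|a-b| \leq 2r$. For $\tau \in \Kbar$ with $|\tau|<s$, the substitution
$t \mapsto (1+\tau)t$ extends to an isometric automorphism of $\Kbar$, hence of
$C$. Therefore
\[
\Big| \sum_i b_i t^i \big((1+\tau)^i - 1\big) \Big| \leq 2r.
\]
The sum is a power series in a $p$-power root of $\tau$. Its coefficient of
$\tau^{1/p^h}$ is $\sum_i i_h b_i t^i$, where $i_h$ is the digit of $p^{-h}$ in
the $p$-adic expansion of $i$. By Cauchy's estimate,
$|b_i t^i| \leq 2r s^{-1/p^h}$ whenever $i_h \neq 0$. Each $i \notin p^{-m}\ZZ$
has a nonzero digit $i_h$ with $h>m$, so we may discard all such terms from $b$.
\end{proof}

\begin{prop} \label{prop:alg}
Suppose $\xi_n$ is special of level $n$, for $n$ in an infinite set. Then the
radius of $\xi_n$ tends to $0$, and along a subsequence the discs $\xi_n$ converge
in $X(C)$ to a point of $X(\Kbar)$.
\end{prop}
\begin{proof}
Put $G = \widehat B_X$ and $d = \dim G$. Let $\pi_n: G_n \to G$ be the
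generically \'etale isogeny over $\calO$ whose group is the image of $T(G)$ in
$T/p^nT$. (One obtains $G_n$ by dividing $G$ by the closure of a subgroup scheme
of the generic fibre of $G[p^n]$.) Over a formal fibre, $X_n$ is a disjoint union
of copies of $\iota^* G_n$. The Jacobian determinant of $\pi_n$ has constant
absolute value $\delta_n$. Each nontrivial step $G_{n+1} \to G_n$ is ramified on
the special fibre, so $\delta_n$ decreases to $0$.

We first compare successive $\delta_n$. By Hensel's lemma, $\pi_n$ is trivial over
$U(\rho)$ if $\rho < \delta_n^2$. Conversely, if it is trivial over $U(\rho)$,
Cauchy's estimate for a section gives $\delta_n \geq \rho^d$. Since $[p]$ is
finite, there are $\rho_0$ and $m$ with $|[p]x| \geq |x|^m$ on $U(\rho_0)$. For
$\rho<\rho_0$, the set $U(\rho) \cap [p]^{-1}U(\rho^m)$ is then open and closed in
$[p]^{-1}U(\rho^m)$, and it maps to $U(\rho^m)$ by a finite universal
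homeomorphism. The pullback of $\pi_{n+1}$ by $[p]$ is a union of copies of
$\pi_n$. So if $\pi_n$ is trivial over $U(\rho)$, then $\pi_{n+1}$ is trivial over
$U(\rho^m)$. We conclude that $\delta_{n+1} \geq \delta_n^{2md}$ for large $n$.

Next we bound the radii. There is an invariant form $\omega$ on $G$, with a
coefficient of size at least $\delta_{n-c}^{-1/d}$, such that
$\pi_{n-c}^*\omega$ is integral. If $X_{n-c}$ is trivial over a closed disc $D$,
then $\iota|_D$ lifts to $G_{n-c}$, so $|\omega|_D \leq 1$. Every neighborhood of
a point of type $2$ contains closed discs of radius arbitrarily close to that of
the point. By Lemma~\ref{lem:lower} and the previous paragraph, there is thus
$\varepsilon>0$ such that for large $n$, all special points of level $n$ have
radius at most $\delta_n^{\varepsilon}$.

By \eqref{eq:count}, the $\xi_n$ reduce to closed points of bounded degree. As $k$
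is finite, we may assume that they lie in one formal fibre $\calU$. Enlarge $K$ so
that $\calU$ has a rational point and its ring is $\calO[[z]]$ or
$\calO[[z,z']]/(zz'-t^b)$, and view $\calU$ inside the $z$-line.

Let $\gamma$ be an isometric $k$-automorphism of $C$ with
$|\gamma(t)/t-1| < \delta_n^2$. It acts on $\calU$, and takes the cover
$\pi_n(x) = \iota(z)$ to the cover $\pi_n^\gamma(x) = \iota^\gamma(z)$. The two
systems of equations differ by less than $\delta_n^2$, so by Hensel's lemma the two
covers of $\calU$ are isomorphic. The same holds at level $n-c$. Hence $\gamma$
permutes the special points of level $n$ in $\calU$.

Choose a center for each of these discs, and let $P_n$ be the monic polynomial
with these roots. Its degree is bounded by \eqref{eq:count}. Its coefficients
satisfy the hypothesis of Lemma~\ref{lem:ax} with $r = \delta_n^\varepsilon$ and
$s = \delta_n^2$. If $2/p^h<\varepsilon$, their distance to the compact ring
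$\calO^{1/p^h}$ therefore tends to $0$. So a subsequence of the $P_n$ converges to
a monic polynomial over $K^{1/p^h}$, and a further subsequence of the centers of
the $\xi_n$ converges to one of its roots.
\end{proof}

\section{Existence of special points}

We now locate some special points by Artin-Schreier-Witt theory. Let $f$ be a Witt
vector over the ring of functions on a closed unit polydisc over $C$. Put
\[
\|f\|_n = \max_{j<n} |f_j|^{p^{n-1-j}}, \qquad
\partial_n f = \sum_{j<n} f_j^{p^{n-1-j}-1}\, df_j.
\]
Then $\|\cdot\|_n$ is a nonarchimedean norm on the additive group $W_n$. The map
$\partial_n$, due to Serre \cite{se}, is additive and functorial; it kills the
image of $F$ and satisfies $|\partial_n f| \leq \|f\|_n$. The group $W_n/(F-1)W_n$
classifies $\ZZ/p^n$-torsors, and the torsor of $f$ is trivial if $\|f\|_n<1$.
Since $\|Fh\|_n = \|h\|_n^p$, we have for $R \geq 1$:
\begin{equation} \label{eq:cob}
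\text{if $\|f\|_n \leq R$ and the torsor of $f$ is trivial, then
$|\partial_n f| \leq R^{1/p}$.}
\end{equation}

For a Galois cover of the closed unit disc $D$, the \emph{splitting radius} at
$x \in D(C)$ is the supremum of the radii of the closed discs about $x$ over which
the cover is trivial.

\begin{lemma} \label{lem:radius}
Let $f$ be a Witt vector on $D$ with $\|f\|_n \leq R$, where $R>1$, and write
$\partial_n f = b(z)\,dz$. The splitting radius of its torsor at $x$ equals
$|b(x)|^{-1}$ if $|b(x)| > R^{1/2}$, and is at least $R^{-1/2}$ otherwise.
\end{lemma}
\begin{proof}
We may assume $x=0$ and, subtracting a constant, $f(0)=0$. Then
$f_{n-1} = b(0)z + O(z^2)$. On a disc of radius less than $R^{-1/2}$, the
functions $f_0, \dots, f_{n-2}$ and $f_{n-1} - b(0)z$ have norm less than $1$.
There the torsor is induced from $y^p-y = b(0)z$, and the claim follows.
\end{proof}

The next lemma is a simple instance of the radiality phenomena of \cite{tem}.

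\begin{lemma} \label{lem:const}
If a $\ZZ/p^n$-torsor over $D$ contains no point of positive genus, then its
splitting radius is constant on $D(C)$.
\end{lemma}
\begin{proof}
We first show that its components are discs. By induction it is enough to treat a
connected cover $y^p-y = f(z)$. We may take $f$ to be a polynomial with no exponent
divisible by $p$, so that $|f'| = |f| \geq 1$. If $f'$ has no zero in $D$, the
linear term of $f$ strictly dominates, and the cover is a disc with coordinate $y$.

Suppose $f'$ has a zero. If $|f|=1$, the reduction of $f$ has degree at least $2$
and prime to $p$, which gives positive genus above the Gauss point. If $|f|>1$,
expand $f$ about $x$ and again remove the exponents divisible by $p$. The linear
coefficient becomes $\sum_m f^{[p^m]}(x)^{1/p^m}$, where the $f^{[i]}$ are the
divided derivatives. A high $p$-power of this sum is a polynomial in $x$, and it
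differs from the same power of $f'$ by a term of smaller norm. So it vanishes at
some $x \in D$. Centered there, our polynomial has no linear term, and we find
positive genus at the radius where its norm is $1$. Both cases are excluded.

Now let $\pi: D' \to D$ be a component of degree greater than $1$; it is a disc,
Galois over $D$. For $\gamma \neq 1$ in the Galois group, $\gamma z' - z'$ has no
zero, so it has constant absolute value $c_\gamma$. By Weierstrass preparation,
$|\pi(z') - \pi(x')| = \prod_\gamma |z' - \gamma x'|$. Hence the splitting radius
at every point is $\min_{\gamma \neq 1} c_\gamma \cdot \prod_{\gamma \neq 1} c_\gamma$.
\end{proof}

\begin{prop} \label{prop:exist}
Let $X$ be a smooth proper curve of genus $g$ over $K$ with a semistable model.
Let $\be \in \End(\Jac X) \otimes \ZZ_p$ be an idempotent with
$\be T(\widehat B_X) \neq 0$. Define special points using $T = \be T(\Jac X)$ and
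an integer $c$ with $p^c > 8g$. Then for large $n$ there is a nonzero form
$\omega_n \in \be^* H^0(X_C, \Omega^1)$ with the following property. Each
component of the complement of the skeleton which contains a zero of $\omega_n$
also contains a special point of level $n$.
\end{prop}
\begin{proof}
Let $\psi$ run through a basis of $\Hom(T, \ZZ_p)$. Each $\psi$ gives a
$\ZZ_p$-torsor on the generic fibre of $\widehat B_X$. The canonical torsor is
connected, so one of these is nontrivial on some closed polydisc. Choose a strictly
larger polydisc $U = U(\rho_0)$, and rescale its coordinates $x_i$ to have norm $1$.
The group law stays integral.

Working one component at a time, as in \cite{kw}, we can represent $\psi$ on $U$ by
\[
f_\psi = \sum_{j \geq 0} \sum_I V^j [a_{I,j}\, x^I],
\]
where each inner sum is finite and no multi-index $I$ is divisible by $p$. Then
\[
\partial_n f_\psi = \sum_{j<n} \sum_I (a_{I,j}\, x^I)^{p^{n-1-j}} \dlog x^I.
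\]
The monomials here are distinct and $\dlog x^I \neq 0$, so
$|\partial_n f_\psi| = \|f_\psi\|_n = \max |a_{I,j}|^{p^{n-1-j}}$. Put
$R_n = \max_\psi \|f_\psi\|_n$. We have $R_{n+1} \geq R_n^p$, and some $R_n$ exceeds
$1$ by the choice of $U$. Hence $R_n \to \infty$.

Fix a large $n$, and choose $f = f_\psi$ with $\|f\|_n = R_n$. Put
$\theta = \partial_n f$, and let $\mathrm{add}$ be the group law. The torsor is
additive and is fixed by $\be$. So \eqref{eq:cob} shows that
\[
\mathrm{add}^*\theta - \pr_1^*\theta - \pr_2^*\theta \qquad \text{and} \qquad
\be^*\theta - \theta
\]
have norm at most $R_n^{1/p}$. Evaluate the first of these at $(x,0)$ in the
direction of the second factor. We see that $\theta$ is within $R_n^{1/p}$ of the
invariant form $\omega$ with the same value at the origin. Put
$\omega_n = \be^*\omega$. Then $|\theta - \omega_n| \leq R_n^{1/p}$ on $U$, and
$\omega_n$ has norm $R_n$ on $U$.

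Let $x$ be a zero of $\omega_n$ on $X$, and let $D$ be the closed disc of radius
$r = R_n^{-2/p^c}$ about $x$. With $x$ as base point, $\iota$ maps $D$ into $U(r)$.
Since $R_{n-c} \leq R_n^{1/p^c}$, we have $r < \rho_0/R_{n-c}$ for large $n$. Hence
$X_{n-c}$ is trivial over $D$. Write $\iota^*\theta = b(z)\,dz$ in a unit coordinate
on $D$. Then $|b(x)| \leq R_n^{1/p} \leq R_n^{1/2}$. On the other hand,
Lemma~\ref{lem:lower} and the choice of $c$ give $\sup_D |b| > R_n^{1/2}$ for large
$n$. By Lemma~\ref{lem:radius}, the splitting radius of $\psi \bmod p^n$ is not
constant on $D$. By Lemma~\ref{lem:const}, $D$ contains a special point of level $n$.
\end{proof}

\section{Generic cyclic covers}

The hypothesis of Proposition~\ref{prop:exist} asks that the $p$-rank drop under
reduction. We arrange this on cyclic covers, and at the same time force the zeroes
of $\omega_n$ to move. Call a proper curve of genus at least $2$ \emph{rich} if
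\begin{enumerate}
\item every component of its stable reduction has positive geometric genus, and
\item the dual graph has no loops, no bridges, and all valences at least $3$.
\end{enumerate}

\begin{lemma} \label{lem:rich}
Let $Y$ be a non-isotrivial hyperbolic curve over $K$. Then $\Delta_Y$ has
arbitrarily small open subgroups, stable under every automorphism that preserves
the cuspidal inertia groups, whose covers have rich compactification.
\end{lemma}
\begin{proof}
Take a tame Galois cover which is ramified at every cusp and whose compactification
$Y_0$ has genus at least $2$. Then $Y_0$ is not isotrivial, since otherwise the
group action, the quotient and the branch locus would be defined over
$\overline{\FF}_p$.

Suppose $Y_0$ has good reduction. A theorem of Tamagawa \cite[Theorem~0.3]{ta04}
says that if a non-isotrivial curve of genus at least $2$ specializes to a smooth
curve over $\overline{\FF}_p$, the specialization map of geometric fundamental
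groups is not an isomorphism. So some Galois \'etale cover of $Y_0$ does not extend
to an \'etale cover of the smooth model. This cover has bad reduction. Otherwise its
group would act faithfully on a smooth special fibre, and the map of models would be
\'etale by purity.

A quotient of a smooth model by a finite group is smooth, so bad reduction passes to
Galois covers. Hence every small enough characteristic open subgroup of $\Delta_Y$
gives a compactified cover $Y_1$ with singular stable reduction. Some characteristic
\'etale $\ell$-cover $Y_2$ of $Y_1$ has all components of positive genus
\cite[Remark~1.1.5]{mo07a}. Let $Y_3 \to Y_2$ be the cover with group
$H_1(Y_2, \FF_\ell)$. It unwinds all loops. Each edge stabilizer has index at least
$\ell^2$ in the adjacent vertex stabilizers. So the preimage of an edge has all
valences at least $\ell^2$, and contains a cycle; by transitivity it contains no
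bridge. Thus $Y_3$ is rich.
\end{proof}

Let $Y$ be rich of genus $g$, with dual graph $\calG$. Put $N = p^\nu-1$. A class
$\chi \in H^1(Y_{\Kbar}, \mu_N)$ defines a connected cover $Y_\chi$ with group
$\mu \subseteq \mu_N$. Let $A_\chi$ be the quotient of $\Jac(Y_\chi)$ belonging to
the faithful characters of $\mu$. It is a direct factor up to an isogeny of degree
prime to $p$. Let $\be_\chi \in \ZZ_p[\mu]$ be the idempotent belonging to the
characters $\zeta \mapsto \zeta^{p^j}$.

\begin{prop} \label{prop:generic}
Let $\Sigma$ be a finite set of rational points of the skeleton of $Y$ which contains
the vertices. As $\nu \to \infty$, the proportion of $\chi$ with the following
properties tends to $1$.
\begin{enumerate}
\item[(a)] $A_\chi$ is ordinary and has good reduction after enlarging $K$.
\item[(b)] If $\widehat A_\chi$ is its formal group, then
$\be_\chi T(\widehat A_\chi)$ has rank at least $2$.
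\item[(c)] Every nonzero form in $\be_\chi^* H^0(Y_{\chi,C}, \Omega^1)$ has a zero
whose image in $Y^{\an}$ retracts to a point outside $\Sigma$.
\end{enumerate}
\end{prop}
\begin{proof}
On the annulus of an oriented edge $e$, with coordinate $z$, the class $\chi$ is the
Kummer class of $z^{a_e}$ for some $a_e \in \ZZ/N$. The map $\chi \mapsto a = (a_e)$
is a surjection onto the group of flows $H_1(\calG, \ZZ/N)$. As there are no bridges,
each $a_e$ is equidistributed. So for most $\chi$, and for every $e$, the residues
$p^j a_e$ with $0 \leq j<\nu$ are distinct and nonzero. We assume this from now on.

(a) All edges have nontrivial stabilizers in $\mu$. So no faithful character occurs in
the homology of the dual graph of $Y_\chi$, and $A_\chi$ has good reduction.

By Raynaud \cite{ray}, there is a divisor $\Theta$ in $\Jac(Y^{(p)})$ such that
Frobenius is injective on $H^1(L)$ for all $L \notin \Theta$. This divisor contains
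$O(N^{2g-2})$ points killed by $N$. To see this, intersect it with the preimage under
$[N]$ of a curve of bounded degree which passes through $0$ and does not lie in
$[N]\Theta$. Now $A_\chi$ is ordinary unless a unit multiple of $\chi$ lies on
$\Theta$. This excludes $O(N^{2g-1})$ of the $N^{2g}$ classes.

(b) Let $w$ be an endpoint of a longest simple path in $\calG$. All edges at $w$ end
on that path, so there are three edges $e_1,e_2,e_3$ at $w$ such that each pair lies
on a simple cycle. Orient the edges at $w$ outwards, and consider the sum of
fractional parts
\[
S(x) = \sum_{e \text{ at } w} \langle x_e \rangle, \qquad
x \in H_1(\calG, \RR/\ZZ).
\]
The cycles just mentioned show that no other $x_e$ in this sum is proportional to
$x_{e_1}$. So $S$ jumps at a general point of the subtorus $x_{e_1}=0$, and it takes
different values on two nonempty open sets.

In a basis of $H_1(\calG,\ZZ)$, the point $a/N$ has a base $p$ expansion of period
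$\nu$, on which multiplication by $p$ acts as a shift. Most such expansions contain
any prescribed block of digits. Hence for most $\chi$, the number $S(p^j a/N)$ depends
on $j$.

Let $Z$ be the normalized preimage of the component $Y_w$. The eigenspaces of $\mu$ in
$\be_\chi H^1(Z,\calO_Z)$ have dimensions $g(Y_w) - 1 + S(\pm p^j a/N)$, with a fixed
sign. Frobenius permutes them cyclically, so it cannot be bijective. Thus
$\be_\chi A_\chi[p^\infty]$ has ordinary generic fibre and nonordinary special fibre,
and its \'etale rank drops. So $\be_\chi T(\widehat A_\chi)$ is a nonzero module over
$W(\FF_{p^\nu})$, which proves (b).

(c) Fix a simple cycle in $\calG$. Cut it into $L$ segments of equal length, so that
all its points in $\Sigma$ are endpoints. Let $e(i)$ be the edge containing the $i$-th
segment. Suppose that $\omega = \sum_j \omega_j$ is a nonzero sum of eigenforms for
the characters $\zeta \mapsto \zeta^{p^j}$, with no zero above the open segments.

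The function $\max_j \log \|\omega_j\|$ descends to a continuous function on the cycle.
Over the edge $e$, the form $\omega_j$ is $dz/z$ times a series whose exponents are
congruent to $\pm p^j a_e/N$ modulo $\ZZ$, again with a fixed sign. These classes are
distinct, so our function equals $\log\|\omega\|$ there. As $\omega$ has no zero above
a segment, one monomial dominates along it. The slopes around the cycle add up to zero,
so
\[
\sum_{i=1}^L p^{j_i} a_{e(i)} \equiv 0 \pmod N
\]
for some $j_1, \dots, j_L \in \{0,\dots,\nu-1\}$.

Fix the $j_i$. The left side is a linear form on flows, and it takes the value
$s = \sum_i p^{j_i}$ on our cycle. So it vanishes on a proportion at most $1/m$ of the
flows, where $m$ is the additive order of $s$ modulo $N$. A positive multiple of
$p^\nu-1$ has base $p$ digit sum at least $(p-1)\nu$, while $ms$ has digit sum at most
$L(p-1)(1+\log_p m)$. Hence $m \geq p^{\nu/L-1}$. In total, (c) fails for a proportion
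at most $\nu^L p^{1-\nu/L}$, which tends to $0$.
\end{proof}

\section{Matching points} \label{sec:match}

In this section and the next, $Y$ is a rich proper curve over $K$, $X^\circ$ is a
smooth curve over $K$ with compactification $X$, and
$\alpha: \Pi_{X^\circ} \to \Pi_Y$ is a surjection over $G_K$. We enlarge $K$ so that
$Y$ and $X^\circ$ have stable (pointed) models. For a finite \'etale cover $Y'$ of
$Y_{\Kbar}$, let $X'$ be the compactification of the corresponding connected cover
$X'^\circ$ of $X^\circ_{\Kbar}$. Put
\[
\widetilde X = \varprojlim X'^{\an}, \qquad \widetilde Y = \varprojlim Y'^{\an}.
\]
These spaces are compact, and $\Pi_Y$ acts continuously on both.

The weight filtration of $H_1(X'^\circ, \QQ_\ell)$ has weight $0$ quotient equal to the
homology of the dual graph, and weight $-1$ piece equal to
$\bigoplus_{v \in V(X')} H_1(X'_v, \QQ_\ell)$. Since $\alpha$ commutes with a power of
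Frobenius, it induces a surjection
\begin{equation} \label{eq:gr}
\bigoplus_{v \in V(X')} H_1(X'_v, \QQ_\ell) \longrightarrow
\bigoplus_{w \in V(Y')} H_1(Y'_w, \QQ_\ell).
\end{equation}
For isomorphisms, the next lemma belongs to the combinatorial anabelian geometry of
\cite{mo07a}.

\begin{lemma} \label{lem:vertex}
Each summand on the left of \eqref{eq:gr} maps into a single summand on the right.
\end{lemma}
\begin{proof}
Suppose the summand of $v$ has nonzero components at $w_1 \neq w_2$. Let $\Delta_v$ be
a geometric decomposition group of $v$. For $i=1,2$, choose a character
$c_i: \Delta_{Y'} \to \ZZ_\ell$ which comes from the special fibre, is trivial on all
components other than $Y'_{w_i}$, and is nonzero on $\alpha(\Delta_v)$. Pick
$h \in \alpha(\Delta_v)$ on which both are nonzero, and rescale so that
$c_1(h) = c_2(h)$. Choose $m$ with $c_1(h) \not\equiv 0 \pmod{\ell^m}$.

Let $Y''$ be the cover defined by $(c_1,c_2) \bmod \ell^m$. Its vertex stabilizers lie
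in the two coordinate axes, so the nontrivial cyclic group generated by $h$ acts freely
on its dual graph. Thus $h$ has nonzero class in the homology of the dual graph of
$Y''/\langle h \rangle$, which has weight $0$. But $h$ comes from a decomposition group
on the corresponding cover of $X^\circ$, whose classes lie in weights at most $-1$.
This is a contradiction.
\end{proof}

We write $\alpha(v) = w$ if the summand of $v$ maps nontrivially to that of $w$. This
partially defined map $V(X') \to V(Y')$ is surjective and equivariant. Suppose $v''$
lies above $v$ in a further cover and $\alpha(v)$ is defined. The summand of $v''$
surjects onto that of $v$, so $\alpha(v'')$ is defined and lies above $\alpha(v)$.

A \emph{matched pair} is a point of $\widetilde X \times \widetilde Y$, lying above a
point $(x,y) \in X(\Kbar) \times Y(\Kbar)$, whose stabilizer in $\Pi_Y$ has open image
in $G_K$. The group $\Delta_Y$ acts freely on the points above $y$, so this stabilizer
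is a section over an open subgroup of $G_K$.

\begin{lemma} \label{lem:match}
The points $y$ occurring in matched pairs retract to infinitely many points of the
skeleton of $Y$.
\end{lemma}
\begin{proof}
Given $\Sigma$, choose $\chi$ as in Proposition~\ref{prop:generic}. Enlarge $K$ so that
$Y_\chi$, the corresponding curve $X_\chi$, their semistable models and the action of
$\mu$ are defined over $K$. Put $T = \be_\chi T(\Jac Y_\chi)$. It is ramified by
Proposition~\ref{prop:tate}(a). Through $\alpha$ it is also a quotient of
$T(\Jac X_\chi)$, and being ramified it receives a nonzero map from
$T(\widehat B_{X_\chi})$. Let $Y_n$ and $X_n$ be the two towers.

By Propositions~\ref{prop:exist} and~\ref{prop:generic}(c), for large $n$ there is a
special point $\eta_n \in Y_\chi^{\an}$ of level $n$ whose image retracts outside
$\Sigma$. Choose $w_n \in V(Y_n)$ above it, and $v_n \in V(X_n)$ with
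$\alpha(v_n) = w_n$. The stabilizer of $v_n$ in $T/p^nT$ lies in that of $w_n$. So the
image $\xi_n$ of $v_n$ in $X_\chi^{\an}$ is also special of level $n$. By
Proposition~\ref{prop:alg}, we may assume that $\xi_n$ and $\eta_n$ converge to
algebraic points. The limit of the $\eta_n$ still retracts outside $\Sigma$.

Lift $v_n$ to $\tilde v_n \in \widetilde X$. Applying $\alpha$ at each level gives a
point $\tilde w_n \in \widetilde Y$ above $w_n$, which is fixed by the stabilizer of
$\tilde v_n$. Let $(\tilde x,\tilde y)$ be the limit of $(\tilde v_n, \tilde w_n)$ along
a nonprincipal ultrafilter. By \eqref{eq:count}, the elements $\sigma \in G_K$ which fix
$\xi_n$ for almost all $n$ (in the sense of the ultrafilter) form a subgroup of finite
index. Such a $\sigma$ has lifts fixing $(\tilde v_n, \tilde w_n)$, and the limit of
these lifts fixes $(\tilde x, \tilde y)$. So the stabilizer of $(\tilde x,\tilde y)$ has
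closed image of finite index in $G_K$. This image is open, so the pair is matched.
\end{proof}

We also need to confine the points $x$. For this we use the fact that the action of
inertia detects position on the skeleton; compare \cite{bd}.

\begin{prop} \label{prop:match}
There is an infinite set $\calS$ of matched pairs such that the points $y$ are distinct
and lie in one formal fibre of $Y$, and the points $x$ lie in one formal fibre of $X$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:match}, we can find infinitely many matched pairs for which the $y$
retract to distinct points of one open edge $e$. Only finitely many formal fibres of $X$
are annuli or contain a cusp. So it suffices to rule out two pairs $(x,y)$, $(x',y')$ for
which $x$ and $x'$ reduce to unmarked smooth points of the same component. Enlarge $K$ so
that the four points are rational and both sections are defined on all of $G_K$. Then
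pass to the maximal unramified extension.

The sections of $x$ and $x'$ are now conjugate in the geometrically pro-$\ell$ quotient.
Indeed, on an admissible Galois $\ell$-cover, an inertia element fixing a lift of $x$ acts
trivially on the component to which that lift reduces. It therefore fixes the lifts of $x'$
which reduce to this component. Applying $\alpha$, we find that a finite \'etale cover of
$Y$, whose geometric monodromy is an $\ell$-group, has a rational point above $y$ if and
only if it has one above $y'$.

Let $Z$ be a Cartier divisor on the stable model of $Y$ which is a positive multiple of the
component at one end of $e$. Its intersection numbers $m$, $m'$ with $y$, $y'$ are distinct.
Choose $a$ with $\ell^a \nmid m-m'$. All components have positive genus, so on some \'etale
Galois $\ell$-cover of the model, $\calO(Z)$ has degree divisible by $\ell^a$ on every
component. It is then an $\ell^a$-th power there. On the generic fibre of this cover, extract
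an $\ell^a$-th root of $t^{-m}$ times the canonical section of $\calO(Z)$. The result has a
rational point above $y$ and none above $y'$, a contradiction.
\end{proof}

\section{From points to morphisms}

We keep the notation of Section~\ref{sec:match}. This is where Section~\ref{sec:tate} is
used in earnest.

\begin{lemma} \label{lem:curve}
Let $\calS$ be any set as in Proposition~\ref{prop:match}, and let $\chi$ satisfy (a) and (b)
of Proposition~\ref{prop:generic}. Then there is an irreducible curve
$Z_\chi \subset X_\chi \times Y_\chi$ over $\Kbar$ which dominates both factors, contains the
images of infinitely many pairs of $\calS$, and whose stabilizer in $\mu \times \mu$ lies in
the diagonal.
\end{lemma}
\begin{proof}
Shrink $\calS$ so that its images in $X_\chi$ and $Y_\chi$ lie in fixed formal fibres. Take one
pair as base point, and use its section to descend both curves to $K$. We enlarge $K$ so that
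the base points, the action of $\mu$ and the models are rational. Put $A = A_\chi$ and
$G = \widehat B_{X_\chi}$. Let $H$ be the quotient of $\widehat A$ by its multiplicative part.
Then $T(H) = T(\widehat A)$, and $\dim H = \rank T(H) \geq 2$ by ordinarity and the self-duality
of $A$ up to isogeny. Let $\iota$ and $\iota'$ be the maps from the two formal fibres to $G$
and $H$.

We first find an equation satisfied by the pairs. The homomorphism $\alpha$ induces
$T(\Jac X_\chi) \to T(A)$. By Proposition~\ref{prop:tate}(a), this restricts to a
$\mu$-equivariant map $\beta: T(G) \to T(H)$. Let $(x,y) \in X_\chi \times Y_\chi$ come from
$\calS$, and let $K'$ be a large enough finite extension. The Kummer classes of $x$ and $y$ have
the same image in $H^1(G_{K'}, T(A))$, because both are given by the difference between the
section of this pair and that of the base pair. The quotient $T(A)/T(H)$ is the Tate module of an
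abelian variety over a finite field, so it has no invariants. Hence
$\beta\kappa(\iota x) = \kappa(\iota' y)$ in $H^1(G_{K'}, T(H))$.

Pass to the completed maximal unramified extension $\breve K$ of $K$. Parts (b) and (d) of
Proposition~\ref{prop:tate} give $\mu$-equivariant maps $\phi: G \to E$ and $j: H \to E$. By part
(c), applied to $E$,
\begin{equation} \label{eq:formal}
\phi(\iota x) = j(\iota' y)
\end{equation}
for all our pairs.

Let $R$ be the completed local ring of the product of the two models, over the integers of
$\breve K$, at the closed point to which the pairs reduce. It is noetherian, so the Zariski closure
of the pairs in $\operatorname{Spec} R[1/t]$ has an irreducible component in which infinitely many
of them are dense. Equation \eqref{eq:formal} holds on this component. Since $j \circ \iota'$ is not
constant, the component has dimension $1$. Let $L$ be an algebraic closure of $\breve K$. A branch of
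the component at a closed point gives an arc
\[
\operatorname{Spec} L[[z]] \to X_\chi \times Y_\chi
\]
along which \eqref{eq:formal} holds. Its projection to $Y_\chi$ is nonconstant because the $y$ are
distinct. By \eqref{eq:formal}, so is its projection to $X_\chi$.

We next show that this arc is algebraic. Let $\Lambda_G$ be the $\ZZ_p$-module of homomorphisms from
the formal group $G_L$ to $\widehat{\mathbb G}_m$. Under $\dlog$, a basis of $\Lambda_G$ gives linearly
independent invariant forms, and hence linearly independent global forms on $X_{\chi,L}$. These are fixed
by the Cartier operator. So the form attached to $\lambda \in \Lambda_G$ is $\dlog h_\lambda$ for some
rational function $h_\lambda$.

The arc embeds $L(X_\chi)$ in $L((z))$. Let $q$ be the largest power of $p$ such that the image consists
of $q$-th powers, and put $F_1 = L(X_\chi)^{1/q} \subset L((z))$. Map the arc to $G$, translate it to the
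origin, apply $\lambda$, and take the $q$-th root. This gives $u_\lambda \in 1+zL[[z]]$, depending linearly
on $\lambda$, with
\[
\dlog u_\lambda = \dlog h_\lambda^{1/q} \in \Omega^1_{F_1}.
\]
The embedding of $F_1$ is separable, so these forms are still independent as $\lambda$ runs through a basis.
In particular $u_\lambda$ is a $p$-th power only if $p$ divides $\lambda$. Thus $\lambda \mapsto u_\lambda$
embeds $\Lambda_G$ in $1+zL[[z]]$ with torsion-free quotient. Define $F_2$, $\Lambda_H$ and $u'_\lambda$ in
the same way for $Y_\chi$. As $A$ is ordinary, $\Lambda_H$ has rank $\dim H \geq 2$.

The map $j$ is injective up to isogeny, so a nonzero multiple of each $\lambda \in \Lambda_H$ extends to $E$.
By \eqref{eq:formal}, a power of $u'_\lambda$ lies in the image of $\Lambda_G$, and hence so does $u'_\lambda$
itself. We may therefore write
\[
u'_\lambda = u_{\theta(\lambda)}
\]
for a linear map $\theta: \Lambda_H \to \Lambda_G$. It is $\mu$-equivariant, because $\theta \circ j^*$ is a
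rational multiple of $\phi^*$. Take two members of a basis of $\Lambda_H$. The ratio of the corresponding forms
$\dlog u'_\lambda$ is a nonconstant element of $F_1 \cap F_2$. So $F_1F_2$ has transcendence degree $1$, and the
arc lies on an irreducible algebraic curve $Z_\chi$.

Suppose $(\gamma,\gamma')$ stabilizes $Z_\chi$. It then acts on $F_1F_2$. Applying it to the identity
$\dlog u'_\lambda = \dlog u_{\theta(\lambda)}$ gives
$\dlog u'_{\gamma'\lambda} = \dlog u'_{\gamma\lambda}$. Since $\mu$ acts on $\Lambda_H/p\Lambda_H$ through
faithful characters, $\gamma = \gamma'$.

Finally, infinitely many of our pairs lie on the finitely many conjugates of $Z_\chi$ over $\breve K$. Replace
$Z_\chi$ by a conjugate containing infinitely many of them. It is then defined over $\Kbar$.
\end{proof}

We will use repeatedly that $Y$ is not stable under a nonzero translation of its Jacobian. Such a translation
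would be a nontrivial automorphism of $Y$ acting trivially on homology.

\begin{prop} \label{prop:morph}
There is a unique dominant $\Kbar$-morphism $h: X_{\Kbar}^{\perf} \to Y_{\Kbar}^{\perf}$ which induces the same
map $H_1(X^\circ_{\Kbar}, \QQ_\ell) \to H_1(Y_{\Kbar}, \QQ_\ell)$ as $\alpha$.
\end{prop}
\begin{proof}
Apply Lemma~\ref{lem:curve} to one $\chi$, and let $Z \subset X \times Y$ be the image of $Z_\chi$. Replace $\calS$
by the infinite subset lying above $Z$. Then for every $\chi$ satisfying (a) and (b), the curve $Z_\chi$ lies above
$Z$.

Let $Z'$ be the normalization of $Z$, and let $Z^\circ \subseteq Z'$ be the preimage of $X^\circ$. The monodromy group
of $(\pr_1^*\alpha^*\chi, \pr_2^*\chi)$ on $Z^\circ$ is the stabilizer of $Z_\chi$. Hence
$\pr_1^*\alpha^*\chi = \pr_2^*\chi$. For large $\nu$ this holds for more than half of all
$\chi \in H^1(Y_{\Kbar}, \mu_{p^\nu-1})$, so it holds for all of them. Every power of $\ell$ divides $p^\nu-1$ for
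arbitrarily large $\nu$. Therefore
\[
\pr_{2*} = \alpha \circ \pr_{1*} \quad \text{on } H_1(Z^\circ, \QQ_\ell).
\]

It follows that $\alpha$ kills the classes of the cusps, and that $\Jac(Z') \to \Jac(Y)$ kills the identity component of
the kernel of $\Jac(Z') \to \Jac(X)$. So for points $(x,y)$ and $(x,y')$ of $Z$, the difference $y-y'$ lies in a fixed
finite subgroup of $\Jac(Y)$. If infinitely many fibres of $Z \to X$ had two points, $Y$ would be stable under a nonzero
translation. Thus $\pr_1: Z' \to X$ is purely inseparable, and we take $h = \pr_2 \circ \pr_1^{-1}$.

Two such morphisms induce the same map of Jacobians. They therefore differ by a translation preserving $Y$, and so
coincide.
\end{proof}

\begin{lemma} \label{lem:higher}
Proposition~\ref{prop:morph} also holds if $X = X^\circ$ is a smooth projective variety.
\end{lemma}
\begin{proof}
Let $D \subset X_{\Kbar}$ be a smooth complete intersection curve. By the Lefschetz theorem, $\alpha$ stays surjective on
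$D$, so it yields a morphism $h_D$. The map $\Jac(D) \to \Jac(Y)$ factors up to isogeny through the Albanese variety of
$X$. Hence, for some $m>0$, there is a morphism $f: X_{\Kbar} \to \Jac(Y)$ inducing $m\alpha$ on homology.

For every such $D$, the map $f|_D$ is a translate of $mh_D$, so $f(D)$ is a translate of the curve $[m]Y$. Every finite
subset of $X(\Kbar)$ lies on some $D$. By noetherianity, the whole of $f(X)$ is one translate of $[m]Y$. The map
$Y \to [m]Y$ is generically injective and $X$ is normal, so after a translation $f$ lifts to the required morphism of
perfections. Uniqueness can be checked on the curves $D$.
\end{proof}

\section{Descent along the tower} \label{sec:end}

We now prove Theorem~\ref{thm:main}. Let $K$, $X$ and $Y$ be as in its statement, and let $K_1$ be a local field containing
$K$. Geometric tame fundamental groups do not change on passing from $\Kbar$ to $\Kbar_1$. So an open homomorphism
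$\alpha: \Pi_X \to \Pi_Y$ over $G_K$ induces one over $G_{K_1}$.

By Lemma~\ref{lem:rich}, there is a decreasing sequence of open subgroups $\Delta_i \subseteq \alpha(\Delta_X)$, normal in
$\Pi_Y$ and with trivial intersection, whose compactified covers $Y_i$ are rich. Let $X_i$ be the compactified cover of
$X_{\Kbar}$ belonging to $\alpha^{-1}(\Delta_i)$. Over a finite extension of $K_1$ we are in the situation of
Proposition~\ref{prop:morph} or Lemma~\ref{lem:higher}. So there is a unique dominant morphism
\[
h_i: X_i^{\perf} \to Y_i^{\perf}
\]
over $\Kbar_1$ which induces the same map on $\ell$-adic homology as $\alpha$.

Uniqueness has three consequences. First, $h_i$ is invariant under $\Aut(\Kbar_1/\Kbar)$, so it is defined over $\Kbar$.
Second, $h_i \circ \sigma = \alpha(\sigma) \circ h_i$ for all $\sigma \in \Pi_X$. Third, $h_{i+1}$ descends to $h_i$. Passing
to quotients, we obtain a $G_K$-equivariant dominant morphism $h$ from $X_{\Kbar}^{\perf}$ to the perfection of the
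compactification of $Y_{\Kbar}$.

The image of $h$ contains no cusp. Indeed, the tame ramification indices of $Y_i$ at the cusps are unbounded, whereas the
pullback of $Y_i$ is split by $X_i$, which is \'etale over $X_{\Kbar}$. So $h$ descends to a dominant $K$-morphism
$X^{\perf} \to Y^{\perf}$. The equivariant lifts $h_i$ show that it induces $\alpha$ up to conjugation by $\Delta_Y$. This
proves surjectivity.

Conversely, any dominant morphism inducing $\alpha$ has $\alpha$-equivariant lifts $X_i^{\perf} \to Y_i^{\perf}$. These induce
the same maps on homology as $\alpha$, so they are the $h_i$. This proves injectivity, and completes the proof of
Theorem~\ref{thm:main}.

\end{document}
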